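\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\p}{\mathbf p}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}

\begin{document}

\title[4D cubic NLS beyond the threshold]{Dynamics of solutions beyond the threshold\\ for the 4$d$ energy-critical NLS}
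\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing energy-critical nonlinear Schr\"odinger equation in four dimensions, without symmetry. Ma, Miao, Murphy, and Zheng classified the solutions that have the energy of the ground state and smaller kinetic energy. We treat solutions of arbitrary energy whose potential energy is eventually at most slightly above that of the ground state. Such a solution either scatters or, after subtraction of a free wave, converges in $L^4$ to the orbit of the ground state. The convergence is continuous in time, and the final time may be finite or infinite.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=-F(u),\qquad F(u):=|u|^2u,\qquad u|_{t=0}=u_0\in\dot H^1(\R^4),
\end{equation}
which conserves the energy $E(u)=\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4$. The \emph{ground state}
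\[
W(x)=\bigl(1+\tfrac{|x|^2}{8}\bigr)^{-1}
\]
is a static solution, and it just fails to belong to $L^2$. Its orbit $\W$ consists of the functions
\[
W_{[\theta,\lambda,y]}(x)=e^{i\theta}\lambda^{-1}W\bigl(\tfrac{x-y}{\lambda}\bigr),\qquad(\theta,\lambda,y)\in\R\times(0,\infty)\times\R^4.
\]
A solution \emph{scatters} forward in time if $e^{-it\Delta}u(t)$ converges in $\dot H^1$ as $t\to\infty$. Duyckaerts and Merle \cite{DM} constructed a solution $W^-$ that converges to $W$ forward in time and scatters backward. Up to the energy of $W$, the subcritical dynamics are known.

\begin{theorem}[Dynamics up to the ground state energy, \cite{Dod,MMMZ}]\label{T:old}
Suppose $E(u_0)\le E(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$. Then the solution to \eqref{nls} is global. It scatters in both time directions or equals $W^-$ modulo symmetries (including time reversal).
\end{theorem}

The case $E(u_0)<E(W)$ is due to Dodson \cite{Dod}, and the case of equality is the main theorem of Ma, Miao, Murphy, and Zheng \cite{MMMZ}. The radial versions go back to \cite{KM,DM}. For other dimensions see \cite{KV,SZ,CH} below the threshold and \cite{SZ0,MMMZ,CW} at the threshold. Solutions with $E(u)\le E(W)$ and larger kinetic energy are studied in \cite{MMYZZ}.

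Less is known when $E(u)>E(W)$. For radial solutions in three dimensions with energy slightly above $E(W)$, Nakanishi and Roy \cite{NR} showed that a solution scatters, blows up, or remains near $\W$. Solutions of the last kind can concentrate in finite time \cite{Sch}. Duyckaerts and Roudenko \cite{DR} proved scattering when the potential energy stays strictly below that of $W$; in four dimensions their result is for radial data. For the energy-critical wave equation in dimensions three and five, Duyckaerts, Kenig, and Merle \cite{DKM} identified the profile of non-radial blowup solutions whose norm stays below that of the ground state plus a small constant.

Our main result describes the non-scattering solutions to \eqref{nls} in a similar regime, with no symmetry and with energy as large as we like.

\begin{theorem}[Dynamics beyond the threshold]\label{T:main}
For every $E_0>0$ there exists $\eta>0$ with the following property. Let $u$ be a solution to \eqref{nls} with $E(u)\le E_0$ and maximal forward lifespan $[0,T_+)$, and suppose that
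\begin{equation}\label{hyp}
\limsup_{t\uparrow T_+}\|u(t)\|_4\le\|W\|_4+\eta.
\end{equation}
Then exactly one of the following holds.
\begin{itemize}
\item[(i)] $T_+=\infty$ and $u$ scatters forward in time.
\item[(ii)] There exist $u_+\in\dot H^1$ and parameters $\theta(t),\lambda(t),y(t)$ such that
\[
\lim_{t\uparrow T_+}\bigl\|u(t)-e^{it\Delta}u_+-W_{[\theta(t),\lambda(t),y(t)]}\bigr\|_4=0.
\]
Moreover, $\lambda(t)^2=o(t)$ if $T_+=\infty$, and $\lambda(t)^2=o(T_+-t)$ if $T_+<\infty$.
\end{itemize}
\end{theorem}

The solutions in Theorem~\ref{T:old} satisfy \eqref{hyp} with $\eta=0$. If we bound the kinetic energy instead, no assumption on $E(u)$ is needed.

\begin{corollary}\label{C:kin}
There is an absolute constant $\eta_0>0$ such that every solution with $\limsup_{t\uparrow T_+}\|\nabla u(t)\|_2\le\|\nabla W\|_2+\eta_0$ satisfies \textup{(i)} or \textup{(ii)}. If $\|\nabla u(t)\|_2\le\|\nabla W\|_2$ on $[0,T_+)$, then $u$ scatters forward in time or equals $W$ or $W^-$ modulo symmetries.
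\end{corollary}

At the threshold, only $W$ and $W^-$ fail to scatter. Beyond it, alternative (ii) occurs for a large set of data. Let $e_+$ be the unstable eigenfunction of the linearization at $W$.

\begin{corollary}\label{C:stab}
For every sufficiently small $f\in\dot H^1$ there exists $a\in\R$, with $|a|\lesssim\|\nabla f\|_2$, such that the solution with data $W+f+ae_+$ satisfies \textup{(ii)}.
\end{corollary}

Theorem~\ref{T:main} falls short of soliton resolution in two respects. The constant $\eta$ comes from a compactness argument, and we do not reach the two-bubble level $\|u\|_4^4=2\|W\|_4^4$. Also, the remainder in (ii) is bounded in $\dot H^1$, but we show that it vanishes only in $L^4$.

\subsection{Outline of the proof of Theorem~\ref{T:main}}

Above the threshold, non-scattering solutions need not be almost periodic. However, their rescaled weak limits are \emph{non-radiative}: they emit no free wave in either time direction (Section~\ref{S:nr}). Theorem~\ref{T:main} follows from a Liouville theorem for such solutions (Theorem~\ref{T:L}), in the manner of Martel and Merle \cite{MM}.

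In Section~\ref{S:seq} we show that a nonzero non-radiative solution with $\|U(t)\|_4\le\|W\|_4$ approaches $\W$ along a sequence of times. We use the low-frequency iteration of \cite{KV}, the logarithmic local mass bound of \cite{Dod}, and an interaction Morawetz estimate \cite{CKSTT}. As in \cite{SZ,CW}, the Morawetz estimate improves the decay of the nonlinearity and thereby forces the mass to vanish.

The main step is to show that a non-radiative solution staying near $\W$ is static. The energy no longer controls the distance to $\W$, so the modulated virial argument of \cite{DM,MMMZ} is unavailable. Moreover, Galilean boosts of $W$ are non-radiative and close to $W$ in $L^4$, although they are not in $\dot H^1$. We therefore include the boost among the modulation parameters, and we prove that if $U$ resembles a boosted ground state out to a radius $L$, then it does so out to radius $2L$ (Section~\ref{S:rig}). At low frequencies the gain comes from the divergence of $\int W^2$, which slows the parameters by a logarithm (Section~\ref{S:mod}); compare \cite{HR}. At bounded frequencies it comes from a linear Liouville theorem (Appendix~\ref{S:lin}). Section~\ref{S:main} combines these results with Theorem~\ref{T:old}.

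\section{Notation and preliminary lemmas}

\subsection{Notation} We write $\|\cdot\|_p$ and $\|\cdot\|_{p,\infty}$ for the $L^p$ and weak $L^p$ norms on $\R^4$, and $\langle f,g\rangle=\Re\int f\bar g$. We fix a radial cutoff $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_R=\chi(\cdot/R)$. The Littlewood--Paley projection $P_N$, $N\in2^{\mathbb Z}$, has symbol supported in $\{N/2\le|\xi|\le2N\}$. The space $\mathcal S_0$ consists of the functions with Fourier transform in $C_c^\infty(\R^4\setminus\{0\})$. Implicit constants may depend on a bound $A$ for the $\dot H^1$ norm of the solution.

\subsection{Some standard estimates} We will use $\|\nabla F(f)\|_1\lesssim\|\nabla f\|_2^3$, together with the dispersive and refined Sobolev inequalities
\begin{gather}
\|e^{it\Delta}P_Nf\|_p\lesssim(N^{-2}+|t|)^{-(2-\frac4p)}\|P_Nf\|_{p'},\qquad2\le p\le\infty,\label{disp}\\
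\|f\|_4^2\lesssim\|\nabla f\|_2\sup_NN^{-1}\|P_Nf\|_\infty.\label{ref}
\end{gather}
By \eqref{ref}, a bounded sequence in $\dot H^1$ that stays away from $0$ in $L^4$ has a nonzero weak limit after rescaling and translation. If it has two such limits $f,f'$, in frames that diverge from one another, then the Brezis--Lieb lemma gives
\begin{equation}\label{BL}
\|f\|_4^4+\|f'\|_4^4\le\limsup\|f_n\|_4^4.
\end{equation}
The sharp Sobolev inequality reads $\|W\|_4\|f\|_4\le\|\nabla f\|_2$. Optimizing sequences converge in $\dot H^1$ to multiples of $W$, modulo symmetries and subsequences \cite{Lions}. Also, $\|\nabla W\|_2^2=\|W\|_4^4$.

For a function $f$ on $(-\infty,0]\times\R^4$ we write
\[
\I f=i\int_{-\infty}^0e^{-it\Delta}f(t)\,dt,
\]
interpreted one dyadic frequency at a time.

\begin{lemma}\label{L:duh}
Let $q=\frac{400}{99}$. If $\|\nabla f(t)\|_1\lesssim1$ and $\|f(t)\|_{4/3,\infty}\le\beta$ for all $t$, then
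\[
\int\|e^{-it\Delta}P_Nf(t)\|_p\,dt\lesssim\beta^{\frac{99}{100}}N^{1-\frac4p}\qtq{for}q\le p\le\infty.
\]
\end{lemma}

\begin{proof}
Interpolation with $\|P_Nf\|_1\lesssim N^{-1}$ gives $\|P_Nf\|_{q'}\lesssim\beta^{99/100}N^{-1/100}$. Apply \eqref{disp} with $2-\frac4q=\frac{101}{100}$, and then Bernstein's inequality.
\end{proof}

\subsection{Local theory} A \emph{strong solution} is one given by the usual local theory \cite{KM,KV}. It is continuous in $\dot H^1$, and it can be continued as long as its Strichartz norms are finite. A \emph{weak solution} is a bounded, weakly continuous $\dot H^1$-valued function that solves \eqref{nls} in the sense of distributions.

\begin{lemma}\label{L:weak}
Let $U$ be a weak solution on a compact interval $J$.
\begin{itemize}
\item[(i)] If $U(t_0)=0$ for some $t_0\in J$, then $U=0$.
\item[(ii)] If $\sup_{t\in J}N^{-1}\|P_NU(t)\|_\infty\to0$ as $N\to\infty$, then $U$ is a strong solution.
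\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $F(U)\in L^2_tL_x^{4/3}$, the endpoint Strichartz estimate \cite{KT} gives $U\in L^\infty_tH^1_x$. Then $U_t\in L_t^\infty H_x^{-1}$ and the mass is conserved, so it is zero.

(ii) By \eqref{ref}, $\|P_{>N}U\|_{L^\infty_tL^4_x}\to0$. Let $u$ be the strong solution that agrees with $U$ at some time. On compact parts of its lifespan, $U-u\in L_t^\infty L_x^2\cap L_t^2L_x^4$ as in (i), and $|U|^2+|u|^2$ is the sum of a bounded function and one that is small in $L_t^\infty L_x^2$. Strichartz estimates on short intervals give $U=u$. The same estimate applied to $\nabla u$ shows that $u$ exists on all of $J$.
\end{proof}

\section{Non-radiative solutions}\label{S:nr}

\begin{definition}
The class $\N_A$ consists of the weak solutions $U$ on $\R$ such that $\|\nabla U(t)\|_2\le A$ for all $t$ and $e^{-it\Delta}U(t)\wto0$ as $t\to\pm\infty$.
\end{definition}

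For $\phi\in\mathcal S_0$, the $L^1$ bound on $\nabla F(U)$ gives $|\partial_t\langle U(t),e^{it\Delta}\phi\rangle|\lesssim_\phi\langle t\rangle^{-2}$. Thus each $U\in\N_A$ satisfies
\begin{equation}\label{nonrad}
|\langle U(t),e^{it\Delta}\phi\rangle|\lesssim_\phi\langle t\rangle^{-1}\qtq{and}U(0)=\I F(U),
\end{equation}
as well as the corresponding forward Duhamel formula. By \eqref{nonrad} and Arzel\`a--Ascoli, $\N_A$ is compact in $C_{\rm loc}(\R;L^3_{\rm loc})$. Convergence in this space implies $U_n(t_n)\wto U(t)$ whenever $t_n\to t$. We call a subset \emph{invariant} if it is preserved by phase rotation, scaling, and space-time translation.

\begin{lemma}\label{L:min}
There exists $c_A>0$ such that $\sup_{t,N}N^{-1}\|P_NU(t)\|_\infty>c_A$ for all nonzero $U\in\N_A$. If $\K\subset\N_A$ is closed and invariant and has a nonzero element, then $\|U\|_{L_t^\infty L_x^4}$ attains its infimum on $\K\setminus\{0\}$, and every minimizer is a global strong solution.
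\end{lemma}

\begin{proof}
Let $\mu=\|U\|_{L^\infty_tL^4_x}$. By \eqref{ref} and Lemma~\ref{L:duh},
\[
\mu^2\lesssim\sup_{t,N}N^{-1}\|P_NU(t)\|_\infty\lesssim\mu^{2.97}.
\]
This proves the first claim. We may therefore normalize a minimizing sequence so that $|P_1U_n(0,0)|\ge c_A$, and any limit is a minimizer.

If a minimizer $U$ is not strong, Lemma~\ref{L:weak}(ii) gives $t_n\to t_0$, $N_n\to\infty$, and $x_n$ with $|P_{N_n}U(t_n,x_n)|\gtrsim N_n$. Rescaling around these points produces a nonzero limit $\tilde U\in\K$. For each $s$ we have $U(t_n+sN_n^{-2})\wto U(t_0)$, so \eqref{BL} yields $\|\tilde U(s)\|_4^4+\|U(t_0)\|_4^4\le\mu^4$. By minimality $U(t_0)=0$, which contradicts Lemma~\ref{L:weak}(i).
\end{proof}

\section{A sequential convergence result}\label{S:seq}

\begin{proposition}\label{P:seq}
Let $\K\subset\N_A$ be closed and invariant, with a nonzero element. If $\|U\|_{L_t^\infty L_x^4}\le\|W\|_4$ for all $U\in\K$, then $W\in\K$.
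\end{proposition}

\begin{proof}
Suppose $W\notin\K$. The minimizers in Lemma~\ref{L:min}, together with $0$, form a closed invariant set. We may therefore assume that $\K$ consists of global strong solutions. Write $\rho=|U|^2$, $j=\Im(\bar U\nabla U)$, and $v=j/\rho$, with $v=0$ where $\rho=0$.

\emph{Step 1: coercivity.} We claim that there exists $\sigma\in(0,\frac12)$ such that
\begin{equation}\label{coer}
\int\rho\phi^2\le(1-\sigma)\int\bigl(|\nabla\phi|^2+\tfrac12|v-\xi|^2\phi^2\bigr)
\end{equation}
for all $U\in\K$, all times, all $\xi\in\R^4$, and all nonnegative $\phi\in\dot H^1$.

Otherwise, take counterexamples at time $0$ with $\sigma\to0$ and $\|\nabla\phi_n\|_2=\|\nabla W\|_2$. Since $\int\rho_n\phi_n^2\le\|W\|_4^2\|\phi_n\|_4^2\le\|\nabla\phi_n\|_2^2$, the H\"older and Sobolev inequalities are asymptotically saturated. After rescaling and translating, $\phi_n\to W$ in $\dot H^1$, $\rho_n\to W^2$ in $L^2$, and $v_n-\xi_n\to0$ almost everywhere along a subsequence. As $\int\rho_n|v_n|^2\le A^2$ and $W\notin L^2$, Fatou's lemma forces $\xi_n\to0$. Hence $j_n\wto0$ in $L^{4/3}$. The limit $U\in\K$ has $|U(0)|=W$ and $j(0)=0$, so $U=e^{i\theta}W$. This is a contradiction.

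\emph{Step 2: a solution with small low frequencies.} Let $\beta\in(0,c_A)$ be small. We claim that some nonzero $U\in\K$ obeys
\begin{equation}\label{low}
\|P_NU(t)\|_\infty\le\beta N\qtq{for all $t$ and all}N\le\tfrac12.
\end{equation}
Call $(t,x,N)$ \emph{active} if $|P_NU(t,x)|>\beta N$. This is an open condition on $U$. If the claim fails, every element of the compact set $\{U\in\K:|P_1U(0,0)|\ge\beta\}$ has an active triple with $N\le\frac12$, and finitely many triples suffice. By invariance, any nonzero $U\in\K$ then has an infinite chain of active triples with
\[
C^{-1}N_k\le N_{k+1}\le\tfrac12N_k,\qquad N_k^2|t_{k+1}-t_k|+N_k|x_{k+1}-x_k|\le C.
\]
Rescale the $k$th triple to $(0,0,1)$ and let $k\to\infty$. The limit $\tilde U\in\K$ satisfies $\|P_N\tilde U(t)\|_\infty\ge\beta N$ for arbitrarily large $N$ and bounded $t$. This is impossible for a strong solution.

\emph{Step 3: decay.} Fix $U$ as in \eqref{low} and let $b_N=N^{-1/3}\|P_NU\|_{L_t^\infty L_x^6}$. Then $b_N\lesssim1$, and $b_N\lesssim\beta^{2/3}$ for $N\le\frac12$. By \eqref{disp}, \eqref{nonrad}, and Bernstein's inequality,
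\[
b_N\lesssim N^{1/3}\|P_NF(U)\|_{L_t^\infty L_x^{6/5}}\lesssim N\|P_NF(U)\|_{L_t^\infty L_x^1}.
\]
Comparing $F(U)$ with $F(P_{\le N}U)$, we have
\[
\|P_NF(U)\|_a\lesssim\|P_{>N}U\|_{3a}^3+N^{-1}\|P_{\le N}U\|^2_{4a/(2-a)},\qquad a\in\{1,\tfrac65\}.
\]
Interpolation with $\|P_MU\|_2\lesssim M^{-1}$ bounds the norms of $P_MU$ in $L^{18/5}$, $L^3$, and $L^4$ by $M^{-1/9}b_M^{2/3}$, $M^{-1/3}b_M^{1/2}$, and $b_M^{3/4}$, respectively. The case $a=\frac65$ gives
\[
b_N\lesssim\sup_M\min\bigl(\tfrac MN,\tfrac NM\bigr)^{3/10}b_M^2.
\]
For $\beta$ small, it follows that $\sup_Nb_N/(N^{3/10}+\tau)$ is bounded uniformly in $\tau>0$. Thus $b_N\lesssim N^{3/10}$. The case $a=1$ improves $b_N\lesssim N^\gamma$ to $b_N\lesssim N^{3\gamma/2}+N$ whenever $\gamma\ne\frac23$. Three applications give $b_N\lesssim N$, and so
\begin{equation}\label{L3}
\|P_NU(t)\|_3\lesssim\min(N^{1/6},N^{-1/3}),\qquad f(t):=\|U(t)\|_3^3\lesssim1.
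\end{equation}

We next show that on every ball of radius $R$,
\begin{equation}\label{mass}
\int_{B(y,R)}|P_{\le N}U(t)|^2\lesssim\int_0^{R^2}\frac{f(t+\tau)}{N^{-2}+\tau}\,d\tau+\Bigl(R^2\int_{|\tau|\ge R^2}\frac{f(t+\tau)}{\tau^2}\,d\tau\Bigr)^2.
\end{equation}
Use the two Duhamel formulas to write $P_{\le N}U(t)=X_\pm+Y_\pm$, where $X_\pm$ collects the time lags $|\tau|\le R^2$. With $\psi=\chi_R(\cdot-y)$, Cauchy--Schwarz gives
\[
\int\psi|P_{\le N}U|^2\lesssim|\langle\psi X_+,X_-\rangle|+R^4\bigl(\|Y_+\|_\infty^2+\|Y_-\|_\infty^2\bigr).
\]
Expanding $\psi$ in plane waves shows that $\|e^{i\tau\Delta}\psi e^{i\tau'\Delta}\|_{L^1\to L^\infty}\lesssim\|\hat\psi\|_1(\tau+\tau')^{-2}$. Together with Bernstein's inequality, this gives
\[
|\langle\psi X_+,X_-\rangle|\lesssim\int_0^{R^2}\!\!\int_0^{R^2}\frac{f(t+\tau)f(t-\tau')}{(N^{-2}+\tau+\tau')^2}\,d\tau'\,d\tau,
\]
and \eqref{mass} follows. In particular, the mass of $U(t)$ on any ball of radius $R\ge2$ is $O(\log R)$.

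\emph{Step 4: an interaction Morawetz estimate.} For an even weight $a$, the quantity $M=2\iint\rho(y)\nabla a(x-y)\cdot j(x)\,dx\,dy$ has derivative
\begin{align*}
\mathcal D[a]=\iint\rho(y)\Bigl\{&4a_{kl}\Bigl[\partial_k|U|\,\partial_l|U|(x)+\tfrac12\rho(x)(v(x)-v(y))_k(v(x)-v(y))_l\Bigr]\\
&-\Delta a\,\rho(x)^2-\Delta^2a\,\rho(x)\Bigr\}\,dx\,dy,
\end{align*}
where the derivatives of $a$ are evaluated at $x-y$. Let $a=|x|^{2-\sigma}$ and use the weight $\chi_Ra$; its singularity at the origin is handled by mollification. Young's inequality gives $|M|\lesssim R^4$.

We have $\iint_{|x-y|\le2R}\rho(x)\rho(y)\lesssim R^2\log R$. To see this, tile by cubes of side $R$ and note that the mass $\mu_k$ of the $k$th cube obeys $\mu_k\lesssim\log R$ and $\sum\mu_k^{3/2}\lesssim R^2f$. Summing over dyadic shells in $|x-y|$, we obtain
\[
|\mathcal D[(1-\chi_R)a]|\lesssim R^{-\sigma}\log R.
\]

For the main term, note that $(a_{kl})\ge(2-\sigma)(1-\sigma)|x|^{-\sigma}$ and
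\[
\Delta a=(2-\sigma)(4-\sigma)|x|^{-\sigma},\qquad-\Delta^2a=\sigma(2-\sigma)^2(4-\sigma)|x|^{-2-\sigma}.
\]
For almost every $y$, the function $\phi=|x-y|^{-\sigma/2}|U|$ lies in $\dot H^1$ and
\[
\int|x-y|^{-\sigma}|\nabla|U||^2\,dx=\int|\nabla\phi|^2\,dx-\tfrac{\sigma(4-\sigma)}4\int|x-y|^{-2-\sigma}\rho\,dx.
\]
Applying \eqref{coer} with $\xi=v(y)$, we find
\[
\mathcal D[a]\ge\sigma(2-\sigma)(4-\sigma)Q,\qtq{where}Q:=\iint\frac{\rho(x)\rho(y)}{|x-y|^{2+\sigma}}\,dx\,dy.
\]
Choosing $R=|J|^{1/8}$ gives $\int_JQ\,dt\lesssim|J|^{1-\sigma/10}$ for all long intervals $J$.

The mass of any ball of radius $R$ is $O(Q^{1/2}R^{1+\sigma/2})$, so $\|P_NU\|_\infty\lesssim Q^{1/4}N^{3/2-\sigma/4}$. Interpolating with $L^2$ gives $\|P_NU\|_3\lesssim Q^{1/12}N^{-1/6-\sigma/12}$. Summing with the help of \eqref{L3}, we get $f\lesssim Q^{1/(8+2\sigma)}$. By H\"older's inequality, there exists $c>0$ such that
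\[
\int_Jf\,dt\lesssim|J|^{1-c}\qtq{whenever}|J|\ge1.
\]
We may now send $R\to\infty$ in \eqref{mass} to obtain
\[
\|U(t)\|_2^2\lesssim N^{-2}+\int_0^\infty\frac{f(t+\tau)}{N^{-2}+\tau}\,d\tau<\infty.
\]
The left side is independent of $t$. Average over $t\in[0,T]$, let $T\to\infty$, and then let $N\to\infty$. This gives $U=0$, a contradiction.
\end{proof}

Applied to the closure of a single orbit, Proposition~\ref{P:seq} shows that no nonzero $U\in\N_A$ has $\|U\|_{L^\infty_tL^4_x}<\|W\|_4$. By Lemma~\ref{L:min},
\begin{equation}\label{strong}
\text{every $U\in\N_A$ with $\|U\|_{L^\infty_tL^4_x}\le\|W\|_4$ is a global strong solution.}
\end{equation}

\section{Modulation analysis}\label{S:mod}

For $\p=(\lambda,\theta,y,\xi)$ and $m=(m_1,m_2,m_3,m_4)\in\R\times\R\times\R^4\times\R^4$, set
\[
G_\p f(x)=\lambda^{-1}e^{i\theta+i\xi\cdot(x-y)}f\bigl(\tfrac{x-y}\lambda\bigr),\qquad\mathcal B_m=m_1\Lambda+m_3\cdot\nabla-i(m_2+m_4\cdot x),
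\]
where $\Lambda=1+x\cdot\nabla$. The operators $G_\p$ form a group of isometries of $L^4$. We write $\mathcal B_mW=m\cdot Z$, where $Z=(\Lambda W,-iW,\nabla W,-ixW)$ has ten components $Z_k$. We also put
\[
\V g=W^2(2g+\bar g),\qquad\mathcal L=i(\Delta+\V),\qquad d(f)=\dist_{L^4}(f,\W\cup\{0\}).
\]

Let $U\in\N_A$, and suppose $d(U(t))\le\delta\ll1$ on a half-line $J=(-\infty,t_1]$. Let $\Omega\subset J$ be the set of times at which $U(t)$ is within $\delta$ of $\W$. It is relatively open, since $U$ is continuous in $L^3_{\rm loc}$. For $t\in\Omega$, the implicit function theorem gives a locally unique decomposition
\begin{equation}\label{dec}
U(t)=G_{\p(t)}(W+g(t)),\qquad\langle g(t),\chi Z_k\rangle=0\quad(1\le k\le10),
\end{equation}
with $\p\in C^1$ and $\lambda|\xi|\lesssim\delta$. We set $S=G_\p W$ on $\Omega$, and $S=0$, $\lambda=0$ on $J\setminus\Omega$. The remainder $r=U-S$ satisfies $\|\nabla r\|_{2,\infty}\lesssim1$, and $\|r\|_4\to0$ uniformly as $\delta\to0$.

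On each component of $\Omega$ we use the time $s$ defined by $ds=\lambda^{-2}dt$. A direct computation shows that $w=W+g$ solves
\begin{equation}\label{weq}
w_s=iD+\mathcal B_mw,\qquad D:=\Delta w+F(w)=\Delta g+\V g+O(W|g|^2+|g|^3),
\end{equation}
where
\[
m_1=\tfrac{\lambda_s}\lambda,\qquad m_2=\theta_s-\xi\cdot y_s+\lambda^2|\xi|^2,\qquad m_3=\tfrac{y_s}\lambda-2\lambda\xi,\qquad m_4=\lambda\xi_s.
\]

\begin{definition}
Given a large $L$, let $\eps=L^{-8/5}$ and $\kappa(R)=\eps R^{8/5}$. We say that $H(L)$ holds at time $t$ if
\begin{equation}\label{Ha}
\|r(t)\|_{4,\infty}\le L^{-3/5}
\end{equation}
and, in case $t\in\Omega$,
\begin{equation}\label{Hb}
\|g(t)\|_{L^3(B_R)}\le\eps R^{14/15}\qtq{for}1\le R\le L.
\end{equation}
\end{definition}

Thus \eqref{Hb} says that $g$ has average size $\eps R^{-2/5}$ on $B_R$, which matches the size of $W$ when $R=L$. Let $\vartheta=\int m_2\,ds$, and write $[a]=a(s_1)-a(s_0)$. We define
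\[
\osc(R)=\sup_{|s_1-s_0|\le R^2}\bigl\{|[\log\lambda]|+|[\vartheta]|+R\lambda(s_0)|[\xi]|\bigr\},
\]
where $s_0,s_1$ lie in a common component of $\Omega$.

\begin{lemma}\label{L:mod}
Let $M\ge1$. Suppose $H(L)$ holds on $J$, with $L$ large depending on $M$. Then $|m|\lesssim\eps$ and
\begin{equation}\label{osc}
\osc(R)\lesssim_M\frac{\kappa(R)}{\log2R}\qtq{for}1\le R\le2ML.
\end{equation}
The variable $s$ is unbounded toward each end of a component of $\Omega$, except toward $t_1$ if the component contains it. Finally,
\begin{equation}\label{growth}
\lambda(t)\lesssim\lambda(t')+L^{-1}|t-t'|^{1/2}\qtq{for all}t,t'\in J.
\end{equation}
\end{lemma}

\begin{proof}
By a \emph{bump of scale $\ell$} we mean a function $\phi$ supported in $B_{4\ell}$ with $|\nabla^k\phi|\lesssim_k\ell^{-2-k}$. For $1\le\ell\le L/4$, \eqref{Hb} gives
\begin{equation}\label{bump}
|\langle W,\phi\rangle|\lesssim1,\qquad|\langle g,\phi\rangle|\lesssim\kappa(\ell),\qquad|\langle D,\phi\rangle|\lesssim\ell^{-2}\kappa(\ell).
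\end{equation}
Differentiating the orthogonality conditions and inverting the Gram matrix $\langle Z_l,\chi Z_k\rangle$, we obtain $|m|\lesssim\eps$. If $s$ stays bounded toward an end of a component, then $\p$ converges, and the limiting time belongs to $\Omega$ by weak continuity. This proves the assertion about $s$.

We prove \eqref{osc} first for dyadic $R\le cL$, with $c$ small. Suppose that $\osc(\ell)\le K\kappa(\ell)$ for all dyadic $\ell\le R$, where $K\kappa(R)\ll1$. We will show that for $R$ larger than an absolute constant,
\begin{equation}\label{ind}
\osc(R)\log R\le C\kappa(R)+C_K\kappa(R)^2,
\end{equation}
with $C$ independent of $K$. Since $\osc(1)\lesssim\eps$, and subdivision gives $\osc(2R)\lesssim\osc(R)$ while these quantities are small, an induction then proves \eqref{osc} for $R\le cL$.

Fix $\ell\le R$ and an interval $[s_0,s_1]$ of length at most $\ell^2$. Define a path $\tilde\p(s)$ by
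\[
\tilde\lambda=\tfrac{\lambda}{\lambda(s_0)},\qquad\tilde y=\int_{s_0}^s\tilde\lambda m_3,\qquad\tilde\xi=\lambda(s_0)(\xi-\xi(s_0)),\qquad\tilde\theta=\int_{s_0}^s(m_2+\tilde\xi\cdot\tilde y_s).
\]
Then $\partial_sG_{\tilde\p}=-G_{\tilde\p}\mathcal B_m$, so that $\partial_s(G_{\tilde\p}w)=iG_{\tilde\p}D$. Writing $\kappa=\kappa(\ell)$, we have
\[
|\log\tilde\lambda|+|\tilde\theta|+\ell^{-1}|\tilde y|+\ell|\tilde\xi|\lesssim_K\kappa,\qquad\tilde\theta(s_1)=[\vartheta]+O_K(\kappa^2).
\]
Pair the identity for $G_{\tilde\p}w$ with a bump $\phi$ of scale $\ell$ supported in $B_{2\ell}$, and integrate in $s$. The function $G_{\tilde\p}^*\phi-\phi$ is $O_K(\kappa)$ times a bump, and its second-order Taylor remainder is $O_K(\kappa^2)$ times a bump. Hence \eqref{bump} gives
\begin{equation}\label{one}
-\bigl\langle(\log\tilde\lambda,\tilde\theta,\tilde y,\tilde\xi)(s_1)\cdot Z,\phi\bigr\rangle+[\langle g,\phi\rangle]=\int_{s_0}^{s_1}\langle iD,\phi\rangle\,ds+O_K(\kappa^2).
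\end{equation}

Let $\psi_1=\chi$ and $\psi_\ell=\chi_\ell-\chi_{\ell/2}$ for $\ell\ge2$. We take $\phi=\ell^\nu\psi_\ell Y$, where $(a,Y,\nu)$ is one of
\[
(\log\lambda,\,W,\,0),\qquad(\vartheta,\,i\Lambda W,\,0),\qquad(\xi_j,\,i\partial_jW,\,1).
\]
By parity only one parameter survives in the first term of \eqref{one}. Dividing by $(\ell\lambda(s_0))^\nu$ and using $\tilde\lambda=1+O_K(\kappa)$, we arrive at
\[
c_\ell[a]+[\lambda^{-\nu}\langle g,\psi_\ell Y\rangle]=\int_{s_0}^{s_1}\lambda^{-\nu}\langle iD,\psi_\ell Y\rangle\,ds+O_K\bigl(\kappa(\ell)^2(\lambda\ell)^{-\nu}\bigr).
\]
Here $c_\ell$ equals $-\int\psi_\ell W\Lambda W$, $\int\psi_\ell W\Lambda W$, or $\int\psi_\ell x_jW\partial_jW$, respectively. In each case $|\sum_{\ell\le R}c_\ell|\sim\log R$ for large $R$.

Now take an interval of length at most $R^2$, divide it into $(R/\ell)^2$ pieces, and sum over the pieces and over $\ell\le R$. The errors add up to $O_K(\kappa(R)^2(\lambda R)^{-\nu})$, since
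\[
\sum_{\ell\le R}(\tfrac R\ell)^2\kappa(\ell)^2\ell^{-\nu}=\kappa(R)^2R^{-\nu}\sum_{\ell\le R}(\tfrac\ell R)^{\frac65-\nu}.
\]
The other terms combine through $\sum\psi_\ell=\chi_R$. By \eqref{Hb}, $|\langle g,\chi_RY\rangle|\lesssim\kappa(R)R^{-\nu}$. Since $(\Delta+\V)(iY)=0$, the linear part of $\langle iD,\chi_RY\rangle$ involves only $[\Delta,\chi_R]Y$. The nonlinear part is $O(\eps^2)$, and $\eps\le R^{-8/5}$. Thus
\[
|\langle iD,\chi_RY\rangle|\lesssim\eps R^{-\frac25-\nu}+\eps^2\lesssim\kappa(R)R^{-2-\nu}.
\]
This proves \eqref{ind}. The range $cL\le R\le2ML$ follows by subdivision.

Finally, if $|t-t'|\le L^2\lambda(t)^2$, then \eqref{osc} shows that $t'$ lies in the component of $t$ and $\lambda(t')\sim\lambda(t)$. This gives \eqref{growth}.
\end{proof}

\section{Proof of a rigidity result}\label{S:rig}

\begin{theorem}\label{T:rig}
For each $A$ there exists $\delta>0$ such that the following hold for $U\in\N_A$.
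\begin{itemize}
\item[(i)] If $d(U(t))\le\delta$ for all $t\in\R$, then $U$ is a static element of $\W\cup\{0\}$.
\item[(ii)] If $U$ is a nonzero strong solution and $d(U(t))\le\delta$ for all $t\le0$, then $E(U)=E(W)$.
\end{itemize}
\end{theorem}

We deduce this from the following self-improving property of $H(L)$.

\begin{proposition}\label{P:imp}
There exist $\delta,L_0,C_0>0$, depending on $A$, with the following property. If $L\ge L_0$, and if $d(U(t))\le\delta$ and $H(L)$ hold for all $t\le t_0+C_0\lambda(t_0)^2$, then $H(2L)$ holds at $t_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:rig}]
Decrease $\delta$ so that $d(U(t))\le\delta$ implies $H(L_0)$.

(i) By iteration, $H(L)$ holds at all times for arbitrarily large $L$. Thus $r=0$ and $m=0$. On $\Omega$ we must have $\xi=0$, because $G_\p W\in\dot H^1$ while $W\notin L^2$. Hence $\p$ is constant on each component, and $\Omega$ is empty or equal to $\R$.

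(ii) By continuity, $\Omega$ is empty or equal to $(-\infty,0]$. In the first case, iteration gives $U=0$. In the second, take $s=0$ at $t=0$. We may assume $L_0$ is so large that $\lambda$ is nearly constant on $s$-intervals of length $2C_0$. Then $H(2^kL_0)$ holds for $s\le-2C_0k$, and so $|m|+\|r\|_{4,\infty}\lesssim e^{cs}$.

It follows that $\lambda$ and $\xi$ converge exponentially as $s\to-\infty$. The limit of $\xi$ is zero, since recentered weak limits of $U$ belong to $\dot H^1$. Thus $y$ and $\theta$ converge exponentially as well. After applying a symmetry and \eqref{ref}, we find that $z=U-W$ obeys $\|z(t)\|_4\lesssim e^{ct}$ for some $c>0$.

On unit intervals far in the past, Strichartz estimates bound $\nabla U$ in $L^2_tL^4_x$ uniformly, as in Lemma~\ref{L:weak}. Write $F(U)-F(W)=\V z+z'$. On $[t-1,t]$ we then have
\[
\|\nabla z'\|_{L^2_tL_x^{4/3}}\lesssim e^{ct},\qquad\|\langle x\rangle\V z\|_{L^2_tH^{1/2}_x}\lesssim e^{ct/2},
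\]
where the second bound follows by interpolation between $L^2$ and $H^1$. The dual of the local smoothing estimate \cite{KY} is $\|\int e^{-it\Delta}f\,dt\|_{H^1}\lesssim\|\langle x\rangle f\|_{L_t^2H_x^{1/2}}$. Using this and Strichartz estimates in the Duhamel formula for $z$ from $-\infty$, we get $\|\nabla z(t)\|_2\lesssim e^{ct/2}$. Hence $E(U)=E(W)$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:imp}}

Suppose there is a sequence of counterexamples with $\delta\to0$, $L\to\infty$, and $C_0\to\infty$. We omit the index of the sequence, and $o(\cdot)$ refers to the limit along it. Normalize so that $t_0=0$ and, if $0\in\Omega$, so that $\p(0)=(1,0,0,\xi_0)$. Then $\xi_0\to0$.

\emph{Step 1: decomposition of the nonlinearity.} Write $F(U)=F(S)+F_1+F_2$, where $F_1=\lambda^{-2}G_\p(\chi_{L/2}\V g)$ on $\Omega$ and $F_1=0$ elsewhere. Each of the three terms has gradient bounded in $L^1$. By \eqref{Hb},
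\begin{equation}\label{F1}
\|F(S)\|_1\lesssim\lambda,\qquad\|F_1\|_a\lesssim\eps\lambda^{\frac4a-3}\qtq{for}1\le a\le\tfrac32.
\end{equation}
In the variables of $g$, we have $|F_2|\lesssim|g|^3+W|g|^2+1_{|x|\ge L/2}W^2|g|$. By \eqref{Hb}, $\|Wg^2\|_{L^{4/3}(B_L)}\lesssim\eps^2L^{1/5}=L^{-3}$. For the other terms we use \eqref{Ha} and $\|W\|_{L^4(|x|\ge L/2)}\lesssim L^{-1}$. Off $\Omega$ we have $F_2=F(r)$. Thus $\|F_2\|_{4/3,\infty}\lesssim L^{-9/5}$ at all times. Lemma~\ref{L:duh} gives, for $p\ge q$,
\begin{equation}\label{F2}
\|P_N\I F_1\|_p\lesssim L^{-3/2}N^{1-\frac4p},\qquad\|P_N\I F_2\|_p\lesssim L^{-7/4}N^{1-\frac4p}.
\end{equation}
By \eqref{nonrad},
\begin{equation}\label{r0}
r(0)=\bigl(\I F(S)-S(0)\bigr)+\I F_1+\I F_2.
\end{equation}

\emph{Step 2: the field of the moving ground state.} Suppose $0\in\Omega$. Fix $M\ge1$ and let $T=M^2L^2$. By Lemma~\ref{L:mod}, $[-T,0]\subset\Omega$, and $\lambda\to1$, $\xi\to0$ uniformly on this interval. Let $S^0$ be the Galilean boost of the static solution $W$ with $S^0(0)=S(0)$. Since $S(0)=\I F(S^0)$, we may write
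\[
\I F(S)-S(0)=\I\bigl(F(S)-F(S^0)\bigr)=\Gamma_0+\Gamma_\infty,
\]
where $\Gamma_0$ is the integral over $[-T,0]$. For $t\le-T$, \eqref{growth} and \eqref{F1} give $\|F(S)-F(S^0)\|_1\lesssim|t|^{1/2}/L$. Hence
\begin{equation}\label{Ginf}
\|\Gamma_\infty\|_\infty\lesssim M^{-1}L^{-2},\qquad\|P_N\Gamma_\infty\|_{10}\lesssim N^{2/5}L^{-6/5}.
\end{equation}

We claim that $\|\Gamma_0\|_{10}\lesssim_M\eps$, and that if $m/\eps\to0$ weak-$*$ on bounded intervals, then
\begin{equation}\label{G0}
\|\Gamma_0\|_{10}\le CM^{-8/5}\eps+o(\eps),
\end{equation}
with $C$ independent of $M$. A Galilean transformation changes neither $m$ nor $\|\Gamma_0\|_{10}$. In proving the claim we may therefore assume $\xi_0=0$ and $S^0=W$.

For $N^{-2}>T$, Bernstein's inequality gives $\|P_N\Gamma_0\|_{10}\lesssim TN^{18/5}$. For $N^{-2}\le T$, let $f=1_{[-T,0]}P_N(F(S)-W^3)$ and observe that
\[
(e^{iN^{-2}\Delta}-1)P_N\Gamma_0=i\int_\R e^{-it\Delta}\bigl(f(t+N^{-2})-f(t)\bigr)\,dt.
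\]
Since $4<2\pi$, the multiplier on the left has a smooth inverse near the support of $P_N$. Thus \eqref{disp} yields $\|P_N\Gamma_0\|_{10}\lesssim j_N+(NT)^{-8/5}$, where
\[
j_N=\int_{-T}^0N^{2/5}(N^{-2}+|t|)^{-8/5}\|f(t+N^{-2})-f(t)\|_1\,dt.
\]
The terms $TN^{18/5}$ and $(NT)^{-8/5}$, summed over their ranges, contribute $O(T^{-4/5})=O(M^{-8/5}\eps)$.

To estimate $j_N$, first let $R=N^{-1}\ge1$ and $\varrho=(R^2+|t|)^{1/2}$. Since $\xi(0)=0$, Lemma~\ref{L:mod} shows that on $[t,0]$,
\[
|\xi|+|y'|\lesssim_Mb:=\frac{\eps\varrho^{3/5}}{\log2\varrho},\qquad|\theta'-\vartheta'|\lesssim_Mb^2.
\]
Also $Rb\lesssim_M1$. Using \eqref{osc} at scale $R$, we find that the increments of $\lambda,\theta,\xi$, and $Ny$ over $[t,t+R^2]\cap[-T,0]$ are $O_M(\eps R\varrho^{3/5}/\log2R)$. These increments control $\|f(t+R^2)-f(t)\|_1$, because $\langle x\rangle W^3\in L^1$ and $f(0)=0$. Integrating, we get
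\[
j_N\lesssim_M\frac{\eps}{\log(2/N)}\qtq{for}N\le1.
\]
For $N>1$, the smoothness of $W^3$ gives $\|f(t+N^{-2})-f(t)\|_1\lesssim_M\eps N^{-4}\langle t\rangle^{3/10}$, and so $j_N\lesssim_M\eps/N$.

These bounds are square summable over dyadic $N$. The inequality $\|\Gamma_0\|_{10}^2\lesssim\sum\|P_N\Gamma_0\|_{10}^2$ now gives $\|\Gamma_0\|_{10}\lesssim_M\eps$. If $m/\eps\to0$ weak-$*$, then $\p(t)-\p(0)=o(\eps)$ locally uniformly. Dominated convergence, first in $t$ and then in $N$, gives \eqref{G0}.

\emph{Step 3: improvement of \eqref{Ha}.} We claim that
\begin{equation}\label{ten}
\|P_Nr(0)\|_{10}\lesssim L^{-1}N^{3/5}\qtq{for all}N.
\end{equation}
The last two terms of \eqref{r0} are covered by \eqref{F2}. If $N\lambda(0)>1/L$, the first term is covered by Step 2 with $M=1$. If $N\lambda(0)\le1/L$, then $\|P_NS(0)\|_{10}\lesssim N^{8/5}\lambda(0)$, while \eqref{growth} gives
\[
\|P_N\I F(S)\|_{10}\lesssim\int_0^\infty\frac{N^{2/5}(\lambda(0)+t^{1/2}/L)}{(N^{-2}+t)^{8/5}}\,dt\lesssim N^{8/5}\lambda(0)+L^{-1}N^{3/5}.
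\]
This proves \eqref{ten}. Since $\|P_{>N}r\|_{2,\infty}\lesssim N^{-1}$, we obtain
\[
|\{|r(0)|>\tau\}|\lesssim N^6L^{-10}\tau^{-10}+N^{-2}\tau^{-2}.
\]
Choosing $N\sim\tau L^{5/4}$ gives $\|r(0)\|_{4,\infty}\lesssim L^{-5/8}=o(L^{-3/5})$. So \eqref{Ha} holds with $2L$ in place of $L$, and we may assume from now on that $0\in\Omega$.

\emph{Step 4: the linear limit.} By \eqref{weq} and \eqref{Hb}, along a subsequence $m/\eps\to\bar m$ weak-$*$ and $g/\eps\to h$ weakly in $L^3_{\rm loc}$, locally uniformly in time. The limit is defined for all times because $C_0\to\infty$. As $\p(t)\to(1,0,0,0)$ locally uniformly, we also have $r(t)/\eps\to h(t)$ in the sense of tempered distributions. Moreover,
\begin{equation}\label{lin}
h_t=\mathcal Lh+\bar m\cdot Z,\quad\langle h,\chi Z_k\rangle=0,\quad\|h(t)\|_{L^3(B_R)}\lesssim R^{14/15}\quad(R\ge1),
\end{equation}
and $\bar m$ is bounded. We claim that
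\begin{equation}\label{noin}
\sup_t|\langle h(t),e^{-i\tau\Delta}\phi\rangle|\lesssim_\phi\tau^{-1}\qtq{for}\phi\in\mathcal S_0,\ \tau>0.
\end{equation}
Fix $t$ and $\tau$. On $[-L^2,t]$ we have
\[
\partial_tr=i\Delta r+iF_1+iF_2+\lambda^{-2}G_\p(m\cdot Z).
\]
Pair this with the free wave $e^{i(t'-t-\tau)\Delta}\phi$ and integrate in $t'$. The functions $\hat Z_k$ are smooth away from the origin, and $\lambda\to1$, $\xi\to0$. Thus the projections of $G_\p Z_k$ to a fixed annulus are bounded in $L^1$. Together with \eqref{F1}, this shows that $F_1$ and the last term contribute $O_\phi(\eps/\tau)$. The term $F_2$ contributes $O(L^{-7/4})$ by Lemma~\ref{L:duh}. At $t'=-L^2$, the contribution of $U$ is $O(L^{-2})$ by \eqref{nonrad}, and that of $S$ is $O(L^{-4})$. Dividing by $\eps$ proves \eqref{noin}.

Proposition~\ref{P:lin} below now gives $h=0$ and $\bar m=0$.

\emph{Step 5: improvement of \eqref{Hb}.} Let $\|f\|_X=\sup_{1\le R\le2L}R^{-14/15}\|f\|_{L^3(B_R)}$. Then
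\[
\|f\|_X\lesssim\|f\|_p\quad(3\le p\le10)\qtq{and}\|f\|_X\lesssim L^{2/5}\|f\|_\infty.
\]
Since $|g(0)|=|r(0)|$, it suffices to prove $\|r(0)\|_X=o(\eps)$. Let $P=P_{\le N_*}$ with $N_*\sim L^6$. Bernstein's inequality gives $\|(1-P)r(0)\|_3\lesssim N_*^{-1/3}\sim L^{-2}$. By \eqref{F2},
\[
\|P\I F_2\|_q\lesssim L^{-7/4}N_*^{1/100}=o(\eps).
\]
By \eqref{Ginf} and \eqref{G0}, $\|P(\Gamma_0+\Gamma_\infty)\|_X\le C\eps/M+o(\eps)$ for every $M$.

It remains to treat $P\I F_1$. Fix a small $\tau>0$. By \eqref{F1} and \eqref{growth}, the times $|t|\le\tau$ contribute $O(\eps\tau^{1/3})$ in $L^3$, and the times $|t|\ge1/\tau$ contribute $O(\eps\tau^{1/6})$ in $L^6$. The remaining integral is $O_\tau(\eps)$ in $L^6\cap L^\infty$. On $\tau\le|t|\le1/\tau$, the functions $F_1/\eps$ are bounded in $L^{3/2}$, are tight in $L^1$ by \eqref{Hb}, and converge weakly to $\V h=0$. The kernels of $Pe^{-it\Delta}$ are bounded there and converge locally uniformly. Hence the remaining integral is $o(\eps)$ pointwise. It is then $o(\eps)$ in $X$, by dominated convergence for bounded $R$ and by the $L^6$ bound for large $R$.

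Letting $\tau\to0$ and $M\to\infty$, we conclude that $\|r(0)\|_X=o(\eps)$. Thus $H(2L)$ holds at time $0$, a contradiction.\qed

\section{Proof of the main result}\label{S:main}

\begin{theorem}[Liouville theorem]\label{T:L}
For each $A$ there exists $\eta>0$ such that every $U\in\N_A$ with $\|U\|_{L_t^\infty L_x^4}\le\|W\|_4+\eta$ is a static element of $\W\cup\{0\}$.
\end{theorem}

\begin{proof}
Let $\delta$ be as in Theorem~\ref{T:rig}. We first treat $\eta=0$, in which case all solutions below are strong by \eqref{strong}. Let $U\ne0$. By Proposition~\ref{P:seq}, suitable transforms of $U$ converge to $W$. The convergence at time $0$ is strong in $L^4$, because of the norm bound. Thus $\dist_{L^4}(U(t_n),\W)\to0$ for some sequence $t_n$.

Suppose $U$ is not static. By Theorem~\ref{T:rig}(i), its distance to $\W$ exceeds $\delta$ at some time. After reversing time if necessary, there is a first time $t_n'>t_n$ at which the distance equals $\delta$. Applying symmetries, we obtain $U_n\in\N_A$ and $T_n>0$ such that $\|U_n(0)-W\|_4=\delta$ and
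\[
\dist_{L^4}(U_n(t),\W)\ \begin{cases}=\delta,&t=0,\\ \le\delta,&-T_n\le t\le0,\\ \to0,&t=-T_n.\end{cases}
\]
Let $\tilde U$ be a limit. Then $\tilde U(0)\ne0$. Also $\tilde U(0)\notin\W$, since otherwise the convergence would be strong in $L^4$.

Weak limits of elements of $\W$ lie in $\W\cup\{0\}$. If $T_n\to T<\infty$ along a subsequence, then $\tilde U(-T)\in\W\cup\{0\}$, contradicting uniqueness. So $T_n\to\infty$ and $d(\tilde U(t))\le\delta$ for all $t\le0$. Theorem~\ref{T:rig}(ii) gives $E(\tilde U)=E(W)$. Since $\|\tilde U(0)\|_4\le\|W\|_4$ and $\tilde U(0)\notin\W$, it follows that $\|\nabla\tilde U(0)\|_2<\|\nabla W\|_2$. By Theorem~\ref{T:old}, $\tilde U$ scatters in at least one direction. Its scattering state is zero because $\tilde U\in\N_A$, so $E(\tilde U)=0$. This contradiction settles the case $\eta=0$.

If the theorem fails for $\eta_n\to0$, Theorem~\ref{T:rig}(i) provides counterexamples with $d(U_n(0))>\delta$. After rescaling and translating, they have a nonzero limit, which belongs to $\W$ by the first part. The norm bound again makes the convergence at time $0$ strong in $L^4$, a contradiction.
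\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $A^2=2E_0+\frac12(\|W\|_4+1)^4$. Take $\eta\le1$ as in Theorem~\ref{T:L}, with $(\|W\|_4+\eta)^4<2\|W\|_4^4$. Conservation of energy gives $\limsup_{t\uparrow T_+}\|\nabla u(t)\|_2\le A$. As in Section~\ref{S:nr}, $e^{-it\Delta}u(t)$ has a weak limit $u_+$ as $t\uparrow T_+$. Let $v=u-e^{it\Delta}u_+$. Then
\[
\limsup_{t\uparrow T_+}\|v(t)\|_4\le\|W\|_4+\eta,
\]
by the decay of free waves in $L^4$ if $T_+=\infty$, and by the Brezis--Lieb lemma otherwise. Extend $v$ by zero for $t\ge T_+$ and as a free wave for $t\le0$.

Suppose that $t_n\uparrow T_+$ and that $v_n(t,x)=\lambda_nv(t_n+\lambda_n^2t,x_n+\lambda_nx)$ has a nonzero weak limit at $t=0$. We claim that this limit lies in $\W$, and that $\lambda_n^2=o(t_n)$ if $T_+=\infty$, while $\lambda_n^2=o(T_+-t_n)$ otherwise.

Let $u_n$ and $J_n$ be the corresponding rescalings of $u$ and $[0,T_+)$, so that
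\[
(i\partial_t+\Delta)v_n=-1_{J_n}F(u_n).
\]
Along a subsequence, $v_n\to U$ in $C_{\rm loc}(\R;L^3_{\rm loc})$ and $J_n$ converges to an interval $J_\infty$. If $T_+<\infty$, then $\lambda_n\to0$; otherwise the right endpoint of $J_n$ would tend to $0$ along a subsequence, giving $U(0)=0$. In either case, therefore, the rescalings of a fixed free wave tend weakly to zero. It follows that $U$ is a weak solution on $J_\infty$ that vanishes at any finite endpoint. By Lemma~\ref{L:weak}(i), $J_\infty=\R$, which gives the assertion on $\lambda_n$.

For $\phi\in\mathcal S_0$, the function $\langle v_n(t),e^{it\Delta}\phi\rangle$ has derivative $O(\langle t\rangle^{-2})$. Its limit at $+\infty$ is zero, and its limit at $-\infty$ is $o(1)$ as $n\to\infty$. Hence $U\in\N_A$. Since $\|U\|_{L^\infty_tL^4_x}\le\|W\|_4+\eta$, Theorem~\ref{T:L} proves the claim.

We now show that $d(v(t))\to0$. If $d(v(t_n))\ge c>0$, then \eqref{ref} yields a nonzero rescaled weak limit of $v(t_n)$, which lies in $\W$. After subtracting it, we may extract a second nonzero limit in a frame that diverges from the first. This is also a rescaled weak limit of $v(t_n)$, so it lies in $\W$, contradicting \eqref{BL}.

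By continuity, either $\dist_{L^4}(v(t),\W)\to0$ or $\|v(t)\|_4\to0$. The first case is (ii), with the bound on $\lambda(t)$ supplied by the claim. In the second case, if $T_+<\infty$ then $u\in C([0,T_+];L^4)$, and Lemma~\ref{L:weak}(ii) contradicts maximality. So $T_+=\infty$ and $\|u(t)\|_4\to0$. For large $t_0$, the estimate
\[
\|\nabla u\|_{L^2_tL^4_x}\lesssim1+\|u\|^2_{L^\infty_tL^4_x}\|\nabla u\|_{L^2_tL^4_x}
\]
then closes on $[t_0,\infty)$, and $u$ scatters.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:kin}]
The first assertion follows from the sharp Sobolev inequality and Theorem~\ref{T:main} with $E_0=\frac12(\|\nabla W\|_2+1)^2$. For the second, suppose (ii) holds. Then rescalings of $u(t)$ converge weakly to $W$, and the kinetic energy bound makes the convergence strong in $\dot H^1$. Hence $E(u)=E(W)$. Either $u_0\in\W$ or Theorem~\ref{T:old} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:stab}]
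We use a standard shooting argument and the following facts from \cite[Section~5]{DM} and \cite[Section~6.1]{MMMZ}. The operator $\mathcal L$ has Schwartz eigenfunctions $e_\pm$ with eigenvalues $\pm e_0$, $e_0>0$. The Hessian $\mathcal F$ of $E$ at $W$ satisfies $\mathcal F(e_\pm,e_\pm)=0\ne\mathcal F(e_+,e_-)$. It is coercive on the functions that are $\dot H^1$-orthogonal to $iW,\Lambda W,\partial_jW$ and $\mathcal F$-orthogonal to $e_\pm$.

Near $\W$, write $u=G_\p(W+g)$ with $\xi=0$ and with $g$ satisfying these $\dot H^1$ orthogonality conditions. Let $a_\pm=\mathcal F(g,e_\mp)/\mathcal F(e_+,e_-)$. Then $|m|\lesssim\|\nabla g\|_2$ and
\[
\partial_sa_\pm=\pm e_0a_\pm+O(\|\nabla g\|_2^2),\qquad\|\nabla g\|_2^2\lesssim|E(u)-E(W)|+a_+^2+a_-^2.
\]
Assume $f\ne0$. Let $\beta=K\|\nabla f\|_2$ with $K$ large, and consider $|a|\le2\beta$. Then $E(u)-E(W)=O(\beta^2)$, $|a_-(0)|<\beta$, and $|a_+(0)-a|<\beta$. As long as $|a_+|\le\beta$, the estimates above keep $|a_-|\le\beta$ and $\|\nabla g\|_2\lesssim\beta$. When $|a_+|=\beta$, it is strictly increasing.

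Consequently, the sets of $a$ for which $a_+$ first meets $\{|a_+|\ge\beta\}$ with a given sign are relatively open and disjoint. They contain $2\beta$ and $-2\beta$, respectively, so some $a$ belongs to neither. The corresponding solution stays within $O(\beta)$ of $\W$ on $[0,T_+)$. It satisfies \eqref{hyp} and does not scatter.
\end{proof}

\appendix

\section{The linearized equation}\label{S:lin}

Let $L_+=-\Delta-3W^2$ and $L_-=-\Delta-W^2$, so that $\mathcal L(a+ib)=L_-b-iL_+a$. In $\dot H^1$, the kernel of $L_+$ is spanned by $\Lambda W$ and the $\partial_jW$, and that of $L_-$ by $W$; see \cite{Rey,DM}. Also $L_-(x_jW)=-2\partial_jW$. Thus $\mathcal L$ acts nilpotently on the span of the $Z_k$.

The absence of nonzero embedded eigenvalues was proved by Kim \cite{Kim} in all dimensions $d\ge3$. We include a short four-dimensional proof of what we need. The positivity argument in the non-radial sectors is in the spirit of \cite{LY}.

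\begin{lemma}\label{L:emb}
If $\omega>0$ and $a,b$ are Schwartz functions with $L_+a=\omega b$ and $L_-b=\omega a$, then $a=b=0$.
\end{lemma}

\begin{proof}
We may assume that $a,b$ are real multiples of one spherical harmonic of degree $l$. Here $r=|x|$.

If $l=0$, write $b=W\beta$. Commuting $\Lambda$ with $L_-$ gives
\[
L_+\Lambda b=(\Lambda+2)L_-b-2W^3r\beta'.
\]
Pair $L_+L_-b=\omega^2b$ with $\Lambda b$, and use $\langle f,\Lambda f\rangle=-\|f\|_2^2$. With $j=W^2\beta'$ we have $WL_-b=-(j'+3j/r)$, and so
\[
\omega^2\|b\|_2^2+\|L_-b\|_2^2=2\langle L_-b,W^3r\beta'\rangle=-2\langle j'+3j/r,\,rj\rangle=-2\|j\|_2^2.
\]
Thus $b=0$.

If $l\ge1$, let $c=-b$ and $\phi=-W'>0$. In this sector $L_\pm\phi=q_\pm\phi$, where $q_+=(l(l+2)-3)r^{-2}\ge0$ and $q_-=q_++2W^2$. The radial profiles therefore obey
\begin{equation}\label{wr}
\bigl(r^3\phi^2(a/\phi)'\bigr)'=r^3\phi\,(q_+a+\omega c),\qquad\bigl(r^3\phi^2(c/\phi)'\bigr)'=r^3\phi\,(q_-c+\omega a).
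\end{equation}
After multiplication by $r^{3/2}$, the system for $(a,c)$ is an $O(r^{-2})$ perturbation of $a''=\omega c$, $c''=\omega a$. By Levinson's theorem \cite[Chapter~3]{CL}, a nonzero rapidly decaying solution is asymptotic to a multiple of $r^{-3/2}e^{-\sqrt\omega r}(1,1)$. We may thus assume $a,c>0$ on a maximal interval $(r_0,\infty)$. Integrating \eqref{wr} from infinity shows that $a/\phi$ and $c/\phi$ decrease there, so $r_0=0$. Integrating \eqref{wr} over $(0,\infty)$ now gives zero on the left and a positive number on the right.
\end{proof}

\begin{proposition}\label{P:lin}
If $\bar m\in L^\infty(\R;\R^{10})$ and $h$ satisfy \eqref{lin} and \eqref{noin}, then $h=0$ and $\bar m=0$.
\end{proposition}

\begin{proof}
\emph{Nonzero frequencies.} We use a Wiener-type argument, as in \cite{Bec}. Let $k$ be a real Schwartz function of $t$ with $\hat k\in C_c^\infty(\R\setminus\{0\})$. It has Schwartz primitives of every order. Since $\mathcal L$ is nilpotent on the span of the $Z_k$, there is a bounded $c(t)\in\R^{10}$, with Fourier support in that of $k$, such that
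\[
\tilde h=k*h-c\cdot Z\qtq{solves}\tilde h_t=\mathcal L\tilde h.
\]
The function $\tilde h$ satisfies \eqref{noin} and the growth bound in \eqref{lin}. In particular, $\V\tilde h$ is bounded in $L^1\cap L^{3/2}$, and
\[
\tilde h(t)=i\int_0^\infty e^{i\tau\Delta}\V\tilde h(t-\tau)\,d\tau.
\]
Indeed, the integral converges in $L^3+L^6$. By \eqref{noin} the two sides differ by a polynomial, which vanishes by the growth bound.

Thus $\mathbf z=W(\tilde h,\overline{\tilde h})\in L^\infty_tL^2_x$ solves $\mathbf z=K*\mathbf z$, where
\[
K(\tau)=1_{\tau>0}\,W\begin{pmatrix}ie^{i\tau\Delta}&0\\0&-ie^{-i\tau\Delta}\end{pmatrix}W\mathbf A,\qquad\mathbf A=\begin{pmatrix}2&1\\1&2\end{pmatrix}.
\]
The operators $K(\tau)$ are compact on $L^2$ and norm continuous for $\tau>0$. Since $W\in L^{5/2}\cap L^\infty$, they have norm $O(\langle\tau\rangle^{-8/5})$. Let $\hat K(\omega)=\int e^{i\omega\tau}K(\tau)\,d\tau$.

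We claim that $1-\hat K(\omega)$ is invertible for $\omega\ne0$. By symmetry let $\omega>0$. By the Fredholm alternative, it suffices to consider an element $W\mathbf f$ of the kernel. With $\zeta=W^2\mathbf A\mathbf f\in\langle x\rangle^{-2}L^2$, this means
\[
f_1=(-\Delta-\omega-i0)^{-1}\zeta_1,\qquad f_2=(-\Delta+\omega)^{-1}\zeta_2.
\]
As $\int\mathbf f\cdot\bar\zeta$ is real, $\hat\zeta_1$ vanishes on the sphere $|\xi|^2=\omega$. In this situation, Agmon's theorem \cite[Theorem~3.2]{Ag} shows that $\zeta_1\in\langle x\rangle^{-s}L^2$ with $s>\frac12$ implies $f_1\in\langle x\rangle^{1-s}L^2$. Each iteration gains three powers of decay, so $\mathbf f$ is Schwartz by elliptic regularity. Lemma~\ref{L:emb}, with $a=f_1+f_2$ and $b=f_1-f_2$, gives $\mathbf f=0$.

Fix $\omega\ne0$. Let $\varphi_\mu(t)=\mu\varphi(\mu t)e^{-i\omega t}$, where $\varphi$ is Schwartz and its Fourier multiplier equals $1$ near the origin. Then $K*\varphi_\mu-\hat K(\omega)\varphi_\mu\to0$ in $L^1(\R;\mathcal B(L^2))$ as $\mu\to0$. If $\mathbf z'$ is a piece of $\mathbf z$ with time frequency so close to $\omega$ that $\varphi_\mu*\mathbf z'=\mathbf z'$, then
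\[
(1-\hat K(\omega))\mathbf z'=(K*\varphi_\mu-\hat K(\omega)\varphi_\mu)*\mathbf z'.
\]
For small $\mu$ this forces $\mathbf z'=0$. A partition of unity gives $\tilde h=0$. The orthogonality conditions then yield $c=0$, so $k*h=0$ and $k*\bar m=0$. Since $k$ was arbitrary, the bounded functions $h$ and $\bar m$ are independent of $t$.

\emph{Zero frequency.} Writing $h=a+ib$, we now have
\[
L_+a=-(\bar m_2+\bar m_4\cdot x)W,\qquad L_-b=-\bar m_1\Lambda W-\bar m_3\cdot\nabla W.
\]
Test these against $\chi_R$ and $\chi_Rx_j/R$. The left sides are $O(R^{8/5})$, while $\bar m_1$, $\bar m_2$, and $\bar m_4$ appear with coefficients of size $R^2$, $R^2$, and $R^3$. Hence these three vanish.

It follows that $a$ and $b-\frac12\bar m_3\cdot xW$ are annihilated by $L_+$ and $L_-$, respectively. Their Laplacians lie in $L^{4/3}$, and the growth bound excludes harmonic terms, so both functions belong to $\dot H^1$. Therefore $h$ is a combination of the $Z_k$. The orthogonality conditions give $h=0$, and then $\bar m=0$.
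\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975), 151--218.

\bibitem{Bec} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. \textbf{159} (2011), 417--477.

\bibitem{CW} M. Chen and H. Wang, \emph{Dynamics of subcritical threshold solutions for the three-dimensional energy-critical NLS}, arXiv:2611.09185.

\bibitem{CH} P.-H. Chung and D. Han, \emph{Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.10658.

\bibitem{CL} E. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. \textbf{167} (2008), 767--865.

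\bibitem{Dod} B. Dodson, \emph{Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 139--180.

\bibitem{DKM} T. Duyckaerts, C. Kenig, and F. Merle, \emph{Universality of the blow-up profile for small type II blow-up solutions of the energy-critical wave equation: the nonradial case}, J. Eur. Math. Soc. \textbf{14} (2012), 1389--1454.

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. \textbf{18} (2009), 1787--1840.

\bibitem{DR} T. Duyckaerts and S. Roudenko, \emph{Going beyond the threshold: scattering and blow-up in the focusing NLS equation}, Comm. Math. Phys. \textbf{334} (2015), 1573--1615.

\bibitem{HR} M. Hillairet and P. Rapha\"el, \emph{Smooth type II blow up solutions to the four dimensional energy critical wave equation}, arXiv:1010.1768.

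\bibitem{KY} T. Kato and K. Yajima, \emph{Some examples of smooth operators and the associated smoothing effect}, Rev. Math. Phys. \textbf{1} (1989), 481--496.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. \textbf{166} (2006), 645--675.

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. \textbf{132} (2010), 361--424.

\bibitem{Kim} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

\bibitem{LY} D. Li and K. Yang, \emph{The linearized cubic NLS has no embedded eigenvalue}, preprint.

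\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, I}, Rev. Mat. Iberoam. \textbf{1} (1985), 145--201.

\bibitem{MMMZ} Z. Ma, C. Miao, J. Murphy, and J. Zheng, \emph{Dynamics of subcritical threshold solutions for the 4d energy-critical NLS}, arXiv:2508.02608.

\bibitem{MMYZZ} Z. Ma, C. Miao, K. Yang, X. Zhang, and J. Zheng, \emph{Threshold and below-threshold dynamics for the energy-critical NLS: the higher-kinetic-energy regime}, arXiv:2610.22447.

\bibitem{MM} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. \textbf{79} (2000), 339--425.

\bibitem{NR} K. Nakanishi and T. Roy, \emph{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data}, arXiv:1510.04479.

\bibitem{Rey} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. \textbf{89} (1990), 1--52.

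\bibitem{Sch} T. Schmid, \emph{Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation}, arXiv:2308.01883.

\bibitem{SZ0} Q. Su and Z. Zhao, \emph{Dynamics of subcritical threshold solutions for energy-critical NLS}, Dyn. Partial Differ. Equ. \textbf{20} (2023), 37--72.

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the three-dimensional focusing energy-critical NLS}, arXiv:2609.30228.

\end{thebibliography}
\end{document}
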